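\documentclass[11pt]{article}
\usepackage{times,amsmath,amssymb,amsthm,fullpage}
\usepackage[T1]{fontenc}

\newcommand{\eps}{\varepsilon}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\Ot}{\widetilde{O}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\gap}{\operatorname{gap}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\MaxRect}{\textsc{Max-Weight Rectangle}}
\newcommand{\MaxSub}{\textsc{Maximum Subarray}}
\newcommand{\MaxHalf}{\textsc{Max-Weight Halfspace}}
\newcommand{\MaxRange}{\textsc{Max-Weight Range}}
\newcommand{\Local}{\textsc{Local Range}}
\newcommand{\Band}{\textsc{Band Rectangle}}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}{Definition}

\begin{document}
\title{Maximum Weight Rectangles in Near-Linear Time\\ for Every Distribution}
\author{Claude}
\date{Autonomous unpublished manuscript}
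\maketitle

\begin{abstract}
Suppose that $N$ points in the plane, labelled $+1$ or $-1$, are drawn independently from an unknown distribution. How quickly can we find the axis-parallel rectangle with the largest sum of labels?

The standard algorithms take quadratic time, and Backurs, Dikkala and Tzamos [ICALP'16] explained this by a reduction from weighted clique. We show that for \emph{every} distribution the exact optimum can be found in near-linear time. Our algorithm is correct on all inputs and runs in time $\Ot(N/\delta^2)$ with probability $1-\delta$. The same bound holds for adversarial points whose weights carry a constant amount of independent noise, which covers the \MaxSub{} problem. For halfspaces in $\RR^d$ we lower the classical $O(N^d)$ bound to $O(N^{d/2+\eps})$, again for every distribution. This exponent is optimal unless the worst-case bound can be improved.

The algorithms rest on a new isolation theorem. In any family of $M$ sets with noisy element weights, the best set leads each competitor by the square root of their Hamming distance, up to a factor polylogarithmic in $M$.
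\end{abstract}

\section{Introduction}

In the \MaxRect{} problem we are given $N$ points in the plane with weights of either sign, and we look for an axis-parallel rectangle of largest total weight. Dobkin, Gunopulos and Maass~\cite{DGM96} studied it with weights $\pm1$, where it amounts to finding the rectangle that misclassifies the fewest labelled examples. The best bound we know of in the literature is $O(N^2)$~\cite{BCNP14}. When the points form an $n\times n$ grid we obtain the \MaxSub{} problem, which is classically solved in $O(n^3)$ time.

Backurs, Dikkala and Tzamos~\cite{BDT16} matched both bounds by reductions from \textsc{Max-Weight $k$-Clique} and \textsc{All-Pairs Shortest Paths}. The hypotheses on these two problems have since been refuted by Alman and Vassilevska Williams~\cite{AV26}, with small gains in the exponents. The reductions still show how far away a near-linear worst-case algorithm is. For \MaxRect{} it would find a heaviest $2k$-clique in time $n^{k+1+o(1)}$, and for \MaxSub{} it would find a heaviest triangle in time $n^{2+o(1)}$.

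In learning and statistics, however, the input is a random sample. Nothing is assumed about the distribution, so an adversary may hide a hard instance in it. Does the quadratic barrier persist in this setting?

We prove that it does not, whatever the distribution. There is no assumption of density, margin or general position, and the answer is the exact optimum of the sample. Table~\ref{summary} lists our bounds.

\begin{table}[t]
\centering
\renewcommand{\arraystretch}{1.3}
\begin{tabular}{|c|c|c|}
\hline
Problem & \textbf{Worst case} & \textbf{Random sample or noisy weights}\\
\hline
\MaxRect, $N$ points in $\RR^2$ & $O(N^2)$ \cite{BCNP14} & $\Ot(N)$ \textbf{[this work]}\\
\hline
\MaxSub, $n\times n$ matrix & $O(n^{3-c})$ \cite{TT98,AV26} & $\Ot(n^2)$ \textbf{[this work]}\\
\hline
\MaxHalf, $N$ points in $\RR^d$ & $O(N^d)$ \cite{EOS86} & $O(N^{d/2+\eps})$ \textbf{[this work]}\\
\hline
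\end{tabular}
\caption{\label{summary} Running times for exact solutions. Here $c>0$ is a small constant. The new bounds hold with probability $0.99$. For matrices the model is noisy weights.}
\end{table}

\subsection{Related work on the problems}

For rectangles, $O(N^2\log N)$ algorithms were given in~\cite{DGM96} for unit weights and in~\cite{CDP09} for arbitrary weights. Barbay et al.~\cite{BCNP14} removed the logarithm and also gave bounds that adapt to the sign pattern of the input. The \MaxSub{} problem reduces to the min-plus product~\cite{TT98}, so it inherits the subcubic algorithm of~\cite{AV26} and its refinements~\cite{Maj26,SY26}. Takaoka~\cite{Tak02} obtained nearly quadratic expected time for certain kinds of random matrices. For halfspaces, the standard exact method inspects all cells of the dual arrangement~\cite{EOS86}.

Matheny and Phillips~\cite{MP18,MP21} approximate the optimum within additive error $\eps N$. Their running time is $\Ot(N+\eps^{-2})$ for rectangles and $\Ot(N+\eps^{-d})$ for halfspaces. In the plane this gives error about $\sqrt N$ in near-linear time. We reach error zero at the same cost, up to logarithms. To our knowledge, no earlier exact algorithm for these problems was polynomially faster on samples from an arbitrary distribution than in the worst case.

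\subsection{Our results and techniques}

The two input models are defined in Section~\ref{sec:models}. Our first result is for random samples.

\begin{theorem}\label{thm:sample}
There is a randomized algorithm for \MaxRect{} that is correct on every input with weights in $[-1,1]$ and has the following property. For every distribution on $\RR^2\times\{-1,+1\}$ and every $\delta\ge N^{-1/5}$, on a sample of size $N$ it runs in time $\Ot(N/\delta^2)$ with probability at least $1-\delta$.
\end{theorem}

The algorithm knows neither the distribution nor $\delta$. The same algorithm is fast when the points are fixed and only the weights are random.

\begin{theorem}\label{thm:noise}
Let $N$ arbitrary points in the plane have independent weights in $[-1,1]$, each of variance at least $\sigma^2$, and let $\delta\ge1/N$. With probability at least $1-\delta$ the algorithm of Theorem~\ref{thm:sample} runs in time $\Ot(N/(\sigma\delta)^2)$. In particular, it solves \MaxSub{} on such an $n\times n$ matrix in time $\Ot(n^2/(\sigma\delta)^2)$.
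\end{theorem}

For example, flipping each label of a worst-case $\pm1$ instance with probability $0.01$ makes it solvable in near-linear time.

The method also applies to halfspaces, in every dimension. With labels $\pm1$ this is the problem of finding a linear classifier with the fewest errors on the sample.

\begin{theorem}\label{thm:half}
Fix $d\ge2$ and $\eps>0$. There is a randomized algorithm for \MaxHalf{} in $\RR^d$ whose error probability is $N^{-\omega(1)}$ on every input with weights in $[-1,1]$. With probability at least $1-\delta$, it runs in time $O(N^{d/2+\eps}/\delta^{d})$ on a sample from any distribution, for $\delta\ge N^{-1/5}$, and in time $O(N^{d/2+\eps}/(\sigma\delta)^d)$ on weights with noise $\sigma$, for $\delta\ge 1/N$.
\end{theorem}

In Section~\ref{sec:hard} we observe that any smaller exponent than $d/2$ for random samples would give an exponent smaller than $d$ in the worst case.

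All three theorems come from one probabilistic fact. The isolation lemma~\cite{MVV87} and the winner-gap bounds of Beier and V\"ocking~\cite{BV06} say that random weights separate the best solution from the second best. That gap is too small to help us, since the two solutions may differ in a single point. We show that the gap grows with the distance between the solutions, at all scales simultaneously. Let $w(S)$ be the total weight of a set $S$, and let $X\triangle R$ be the symmetric difference.

\begin{theorem}[Square-root isolation]\label{thm:iso}
Let $\cF$ be a nonempty ordered family of at most $M$ subsets of $[n]$, where $M\ge n$ exceeds an absolute constant, and put $L=\lceil\ln M\rceil$. Let $w_p=\mu_p+\sigma_p\epsilon_p$, where $\mu_p\in\RR$ and $\sigma_p\in[0,1]$ are arbitrary and the $\epsilon_p$ are independent uniform signs. Write $V(S)=\sum_{p\in S}\sigma_p^2$, and let $X$ be the first set in $\cF$ of maximum weight. For every $\delta\in(0,1]$, with probability at least $1-\delta-1/M$,
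\[
w(X)-w(R)\ \ge\ \frac{\delta}{12L^8}\sqrt{V(X\triangle R)}-L^2\qquad\text{for all }R\in\cF .
\]
\end{theorem}

A union bound over pairs of sets would lose a polynomial in $M$. Instead we study the event that a given set wins. It is a monotone intersection of halfspaces of the discrete cube, and we show that only a small \emph{fraction} of it lies near its boundary. Bounds on the absolute measure of such boundaries are due to Nazarov~\cite{Naz03} for Gaussian space, and to Kane~\cite{Kan14} and O'Donnell, Servedio and Tan~\cite{OST22} for the cube. We need a relative bound because the event may have probability only $1/M$. The competition between drift and square-root fluctuation is also familiar from the asymptotics of Kim and Pollard~\cite{KP90}, who need regularity of the distribution.

Isolation turns approximation into exact optimization. If the optimum is known to lie within distance $\rho$ of our current solution, then a solution with error somewhat below $\sqrt\rho$ lies within distance $\rho/2$ of the optimum. For rectangles we find such a solution in time $\Ot(N)$, for every $\rho$. We first round the input to about $N/\sqrt\rho$ points, of which a relevant rectangle gains or loses only about $\sqrt\rho$. We then run an algorithm whose cost is the product of these two numbers. Running times of this product form appear in the work of Chan and Har-Peled~\cite{CH21} on $k$-enclosing rectangles.

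We make no progress on the worst case, and we bound the tail of the running time rather than its expectation. Whether boxes in dimension $d\ge3$ admit time $N^{d/2+o(1)}$ on random samples remains open.

\subsection{Input assumptions}\label{sec:models}

A \emph{sample} consists of $N$ independent draws from a distribution on $\RR^d\times\{-1,+1\}$, with the labels used as weights. This is the model of agnostic learning. The distribution may depend on $N$, it may have atoms, and the label may be a function of the point.

\emph{Weights with noise $\sigma$} are independent random variables in $[-1,1]$, each of variance at least $\sigma^2$, placed on arbitrary points. An adversary chooses their distributions, including their means. This is a smoothed model in the sense of Spielman and Teng~\cite{ST04}.

\section{Preliminaries}

\subsection{Problems studied in this work}

A \emph{range} is the set of input points in a closed axis-parallel rectangle or in a closed halfspace, depending on the problem. Coinciding points count separately, and the empty set is a range. In fixed dimension there are $N^{O(1)}$ ranges. We put $\dist(X,R)=|X\triangle R|$.

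\begin{definition}[\MaxRange{} problem]
Given $N$ points with weights in $[-1,1]$, find a range of maximum weight. For rectangles in $\RR^2$ this is \MaxRect, and for halfspaces in $\RR^d$ it is \MaxHalf.
\end{definition}

\begin{definition}[Isolated instance]
For $s\in(0,1]$, an instance is \emph{$s$-isolated} if every optimal range $X$ satisfies $w(X)-w(R)\ge s\sqrt{\dist(X,R)}-1$ for all ranges $R$.
\end{definition}

Every instance is $N^{-1/2}$-isolated.

\subsection{Tools}

We work in the real RAM. The notation $\Ot$ hides powers of $\log N$, and $N$ is assumed large. Given $M$ and $L=\lceil\ln M\rceil$, a probability is \emph{negligible} if it is $O(e^{-cL^2})$ for a constant $c>0$. A union of $M^{O(1)}$ negligible events is negligible.

We use two standard tail bounds for sums of independent variables. By Bernstein's inequality, if the terms are bounded by a constant and the sum has variance at most $\nu$, then a deviation of more than $L\sqrt\nu+L^2$ from the mean has negligible probability. The same holds for sampling without replacement, with $\nu$ computed for sampling with replacement~\cite{Hoe63}. By Chernoff's inequality, if the terms lie in $[0,2]$, then the sum is below $m/2$ with probability at most $e^{-m/16}$ when its mean is at least $m$. It is above $2m$ with probability at most $e^{-m/6}$ when its mean is at most $m$.

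\begin{lemma}[\cite{ALS21}]\label{lem:als}
Given $m$ vectors $v_i\in\RR^n$ of Euclidean norm at most $1$, a randomized algorithm finds signs $\chi_i$ with $\|\sum_i\chi_iv_i\|_\infty=O(\log(mn/\beta))$ with probability $1-\beta$. Its running time is linear in the number of nonzero entries.
\end{lemma}

A hyperplane \emph{crosses} a simplex if it meets its interior. Simplices may be unbounded.

\begin{lemma}[\cite{CF90,Mat92}]\label{lem:cut}
For $m$ nonvertical hyperplanes in $\RR^d$ and $r\ge1$, space can be covered by $O(r^d)$ simplices, each crossed by at most $m/r$ hyperplanes. To cover the points that lie on no hyperplane and above at most $m/r$ of them, $O(r^{\lfloor d/2\rfloor})$ such simplices suffice. For constant $r$, both covers can be computed in $O(m)$ time.
\end{lemma}

\section{Isolation of the optimal range}\label{sec:iso}

In this section we prove Theorem~\ref{thm:iso} and deduce that both input models produce isolated instances.

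Fix $X\in\cF$. Put $z_p=\epsilon_p$ for $p\in X$ and $z_p=-\epsilon_p$ otherwise, so that $z$ is uniform in $\{-1,1\}^n$. For $R\in\cF$ let $S_R=X\triangle R$. Then
\[
\gap_R(z):=w(X)-w(R)=m_R+\sum_{p\in S_R}\sigma_pz_p
\]
for a constant $m_R$. Let $K$ be the set of $z$ for which $X$ is the first maximizer. Every gap is nonnegative on $K$ and nondecreasing in each coordinate. Hence raising a coordinate of a point of $K$ keeps it in $K$.

Fix also a scale $v\in\{1,2,4,\dots\}$ with $v\le n$, and define
\[
\cR=\{R\in\cF: v\le V(S_R)<2v\},\qquad g=\frac{\delta\sqrt v}{8L^8},\qquad t=\frac{\sqrt v}{L}.
\]

\begin{lemma}\label{lem:boundary}
If $g\ge L^2$, then
\[
\Pr\bigl[z\in K\text{ and }\gap_R(z)<g\text{ for some }R\in\cR\bigr]\ \le\ \frac{\delta}{2L}\Pr[z\in K]+\text{negligible}.
\]
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:iso} from Lemma~\ref{lem:boundary}]
There are at most $2L$ scales, and the probabilities $\Pr[z\in K]$ add up to $1$ over all $X$. So, with probability at least $1-\delta-1/M$, the winner $X$ has $\gap_R\ge g$ for all $R\in\cR$ at every scale with $g\ge L^2$. At the other scales $\gap_R\ge0>g-L^2$. Since $V(S_R)<2v$, we have $g\ge\delta\sqrt{V(S_R)}/(12L^8)$. For sets with $V(S_R)<1$ the claim is trivial.
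\end{proof}

We prove Lemma~\ref{lem:boundary} in three steps:
\begin{enumerate}
\item For almost all $z\in K$, the close competitors of $X$ all overlap one small set.
\item After most coordinates are revealed, this set can be fixed in advance.
\item A slight bias on this set moves almost all of $K$ away from the boundary, and barely changes the measure.
\end{enumerate}
The assumption $g\ge L^2$ gives $v\ge L^{20}$ and $t\ge L^9$. Also $g\le t/2$.

\subsection{Close competitors overlap a small set}

Call $R\in\cR$ \emph{tight} at $z$ if $\gap_R(z)\le t$. A \emph{chain} at $z$ is a sequence $R_1,R_2,\dots$ of tight sets such that, for every $i$,
\[
O_i:=S_{R_i}\cap\bigcup_{j<i}S_{R_j}\qquad\text{satisfies}\qquad V(O_i)<v/L^2 .
\]
Call $z$ \emph{crowded} if it has a chain of length $L^2$.

\begin{lemma}\label{lem:crowded}
The probability that $z$ lies in $K$ and is crowded is negligible.
\end{lemma}

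\begin{proof}
Let $A$ be the set of crowded $z\in K$ with $|\sum_{p\in S_R}\sigma_pz_p|\le2L\sqrt v$ for all $R\in\cR$. The last condition fails with negligible probability, so it suffices to bound $\Pr[z\in A]$.

Form $z'$ from $z$ by resampling each coordinate independently with probability $q=L^{-2}$. Given the set of resampled positions and the values at all other positions, $z$ and $z'$ are independent and identically distributed. By Cauchy--Schwarz,
\begin{equation}\label{eq:cs}
\Pr[z\in A,\ z'\in A]\ \ge\ \Pr[z\in A]^2 .
\end{equation}

Now fix $z\in A$ and a chain of length $L^2$. The variables $y_p=\sigma_p(z'_p-(1-q)z_p)$ are independent, centered and bounded by $2$. The variance of $y_p$ lies between $q\sigma_p^2$ and $2q\sigma_p^2$. For every $i$,
\[
\gap_{R_i}(z')=\gap_{R_i}(z)-q\sum_{p\in S_{R_i}}\sigma_pz_p+\sum_{p\in S_{R_i}}y_p\ \le\ 3t+\sum_{p\in O_i}y_p+\sum_{p\in S_{R_i}\setminus O_i}y_p .
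\]
The sum over $O_i$ has variance at most $2t^2/L^2$. Except with negligible probability, it is at most $2t$ for all $i$. The sum over $S_{R_i}\setminus O_i$ has variance at least $qv/2=t^2/2$. By the Berry--Esseen theorem it is below $-5t$ with probability at least some absolute constant $c_0>0$. These $L^2$ events are independent, because the sets $S_{R_i}\setminus O_i$ are disjoint.

Thus, except with probability $(1-c_0)^{L^2}$ plus a negligible amount, some gap is negative at $z'$, and then $z'\notin A$. The left side of~\eqref{eq:cs} is therefore at most $\Pr[z\in A]$ times a negligible quantity.
\end{proof}

If $z$ is not crowded, take a maximal chain and let $U(z)$ be the union of its sets $S_{R_i}$. It is a union of fewer than $L^2$ sets. By maximality,
\begin{equation}\label{eq:cover}
V(S_R\cap U(z))\ge v/L^2\qquad\text{for every $R$ that is tight at $z$.}
\end{equation}

\subsection{Fixing the small set in advance}

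There is a set $Q\subseteq[n]$ with the following properties, for every $R\in\cR$ and every union $U$ of at most $L^2$ sets $S_{R'}$ with $R'\in\cR$:
\begin{enumerate}
\item[(i)] $V(Q\cap S_R)\le4v/L^5$;
\item[(ii)] if $V(S_R\cap U)\ge v/L^2$, then $V(Q\cap S_R\cap U)\ge v/(2L^7)$.
\end{enumerate}
Indeed, put each element in $Q$ independently with probability $L^{-5}$. There are $e^{O(L^3)}$ conditions, each fails with probability $e^{-\Omega(v/L^7)}$, and $v\ge L^{20}$. We fix such a $Q$.

Call $z$ \emph{regular} if it lies in $K$, is not crowded, and satisfies $|\sum_{p\in Q\cap S_R}\sigma_pz_p|\le t/4$ for all $R\in\cR$. By (i), each of these sums has variance at most $4t^2/L^3$. Together with Lemma~\ref{lem:crowded}, this shows that the irregular points of $K$ have negligible total probability.

Fix the coordinates outside $Q$. It suffices to prove the bound of Lemma~\ref{lem:boundary} inside the resulting subcube, with only regular points counted on the left. From now on, all points and probabilities refer to this subcube. If it has no regular point we are done. Otherwise fix a regular point $z^\circ$, let $\cT$ be the family of sets tight at $z^\circ$, and let $T=Q\cap U(z^\circ)$. By (i), (ii) and~\eqref{eq:cover},
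\begin{equation}\label{eq:T}
V(T)\le\frac{4v}{L^3},\qquad V(S_R\cap T)\ge\frac{v}{2L^7}\quad\text{for all }R\in\cT .
\end{equation}

Suppose that $z$ is regular and $\gap_R(z)<g$ for some $R\in\cR$. Since $z$ and $z^\circ$ agree outside $Q$, we have $\gap_R(z^\circ)\le g+t/2\le t$, so $R\in\cT$. Hence $z$ lies outside the set
\[
G=\{z\in K:\ \gap_R(z)\ge g\text{ for all }R\in\cT\}.
\]
It remains to show that $\Pr[z\in K\setminus G]\le\frac{\delta}{2L}\Pr[z\in K]+\text{negligible}$.

\subsection{Moving away from the boundary}

Let $\eta=\delta/(2L\sqrt v)$. Form $z^+$ from $z$ as follows: for each $p\in T$ with $z_p=-1$, independently change $z_p$ to $+1$ with probability $\eta\sigma_p$.

For $R\in\cT$, the increase $\gap_R(z^+)-\gap_R(z)$ is a sum of independent terms indexed by $p\in S_R\cap T$. The term for $p$ equals $2\sigma_p$ with probability $\eta\sigma_p/2$, and $0$ otherwise. By~\eqref{eq:T}, the mean of the sum is at least $\eta v/(2L^7)=2g$. As $g\ge L^2$, all these increases are at least $g$, except with negligible probability. When this happens and $z\in K$, we have $z^+\in G$. Therefore
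\begin{equation}\label{eq:push}
\Pr[z^+\in G]\ \ge\ \Pr[z\in K]-\text{negligible}.
\end{equation}

The density of $z^+$ with respect to $z$, at a point $x$, is
\[
\prod_{p\in T}(1+\eta\sigma_px_p)\ \le\ \exp\Bigl(\eta\sum_{p\in T}\sigma_px_p\Bigr).
\]
The sum $\sum_{p\in T}\sigma_pz^+_p$ has mean $\eta V(T)$ and variance at most $V(T)$. So, except with negligible probability, the exponent at $x=z^+$ is at most
\[
\eta^2V(T)+\eta L\sqrt{V(T)}+\eta L^2\ \le\ \frac{\delta}{2L}\Bigl(\frac4{L^3}+\frac2{\sqrt L}+\frac{L^2}{\sqrt v}\Bigr)\ \le\ \frac{\delta}{4L}.
\]
It follows that $\Pr[z^+\in G]\le(1+\frac{\delta}{2L})\Pr[z\in G]+\text{negligible}$. Since $G\subseteq K$, combining this with~\eqref{eq:push} gives the required bound. This completes the proof of Lemma~\ref{lem:boundary} and of Theorem~\ref{thm:iso}.

\subsection{Samples and noisy weights are isolated}

\begin{lemma}\label{lem:models}
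Consider rectangles, or halfspaces in a fixed dimension.
\begin{enumerate}
\item For $\delta\ge1/N$, weights with noise $\sigma$ are $\Omega(\sigma\delta/\log^{10}N)$-isolated with probability at least $1-\delta/2$.
\item For $\delta\ge N^{-1/5}$, a sample is $\Omega(\delta/\log^{10}N)$-isolated with probability at least $1-\delta/2$.
\end{enumerate}
\end{lemma}

\begin{proof}
Suppose first that, for some $\alpha\in(0,1]$ and $A\ge1$, a range $Z$ satisfies
\begin{equation}\label{eq:Z}
w(Z)-w(R)\ge\alpha\sqrt{\dist(Z,R)}-A\qquad\text{for all ranges }R .
\end{equation}
An optimal range $X$ then has $\alpha\sqrt{\dist(Z,X)}\le A$. By the triangle inequality,
\[
w(X)-w(R)\ge w(Z)-w(R)\ge\alpha\sqrt{\dist(X,R)}-2A .
\]
The left side is nonnegative, so the inequality stays true if we divide only the right side by $2A$. Thus~\eqref{eq:Z} implies that the instance is $(\alpha/2A)$-isolated.

Choose $M=N^c$, with $c\ge2$ a constant such that any $3N$ points have at most $M$ ranges. Put $a=\delta/(96L^8)$. We apply Theorem~\ref{thm:iso} with $\delta/4$ in place of $\delta$. The other failure probabilities below add up to less than $\delta/4$.

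\paragraph{Noisy weights.} Draw two independent copies $w'_p,w''_p$ of each weight, and let $\mu_p=(w'_p+w''_p)/2$ and $\sigma_p=|w'_p-w''_p|/2$. Then $\mu_p+\sigma_p\epsilon_p$ is one of the two copies chosen at random, so it has the correct distribution. The $\sigma_p$ are independent, and $\mathbb{E}[\sigma_p^2]\ge\sigma^2/2$. By Chernoff's inequality, except with negligible probability, $V(S)\ge\sigma^2|S|/4-L^2$ for every symmetric difference $S$ of two ranges. In particular $\sqrt{V(S)}\ge\sigma\sqrt{|S|}/2-L$. Conditioning on the copies, Theorem~\ref{thm:iso} gives~\eqref{eq:Z} with $\alpha=\sigma a$ and $A=2L^2$.

\paragraph{Samples.} Draw $n=2N+2\lceil L\sqrt N\rceil$ points with labels $\ell_p$, and keep each with probability $1/2$. Except with negligible probability, the number $N'$ of kept points lies in $[N,N+3L\sqrt N]$. Delete $N'-N$ of them, chosen uniformly. (If $N'<N$, use any $N$ indices instead.) The choice of the $N$ surviving indices is independent of the draws, so the result is a sample of size $N$.

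Condition on the $n$ labelled points. Let $w'_p=\ell_p$ if $p$ is kept and $w'_p=0$ otherwise. These weights have the form $\ell_p/2+\epsilon_p/2$. Theorem~\ref{thm:iso} gives a range $Z$ with
\[
w'(Z)-w'(R)\ge a\sqrt{D_R}-L^2\qquad\text{for all }R,
\]
where $D_R=|Z\triangle R|$ is counted among all $n$ points.

The deletion removes a fraction $u\le3L/\sqrt N$ of the kept points. Their contribution to $w'(Z)-w'(R)$ has mean $u(w'(Z)-w'(R))$, and Bernstein's inequality applies with $\nu=uD_R$. So, except with negligible probability, the final weights satisfy for all $R$
\[
w(Z)-w(R)\ \ge\ (1-u)\bigl(a\sqrt{D_R}-L^2\bigr)-L\sqrt{uD_R}-L^2\ \ge\ \frac a4\sqrt{D_R}-2L^2 .
\]
Here we used $u\le1/2$ and $L\sqrt u\le a/4$, which follows from $\delta\ge N^{-1/5}$. Distances in the final sample are at most $D_R$. Hence~\eqref{eq:Z} holds with $\alpha=a/4$ and $A=2L^2$.
\end{proof}

\section{Algorithm for isolated instances}\label{sec:descent}

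We reduce exact optimization to the following intermediate problem. The constant $C\ge1$ will be chosen separately for rectangles and for halfspaces.

\begin{definition}[\Local{} problem]
We are given $N$ points with weights in $[-2,2]$, a range $X$, an integer radius $\rho\ge1$ and an error $\Delta\in[0,\rho]$. Find a range $R$ such that $\dist(X,R)\le C\rho$, and $w(R)\ge w(R')-\Delta$ for every range $R'$ with $\dist(X,R')\le\rho$. The \emph{precision} of the instance is $b=1+\sqrt\rho/\max(\Delta,1)$.
\end{definition}

When solving this problem we may assume $\rho\le N$. Otherwise we replace $\rho$ by $N$ and $\Delta$ by $\min(\Delta,N)$, which at most doubles $b$.

\begin{lemma}[\MaxRange{} $\Rightarrow$ \Local]\label{lem:descent}
There is an algorithm that solves every instance of \MaxRange, given correct answers to \Local. On an $s$-isolated instance it makes $O(\log^2N)$ calls, each of precision $O(1/s)$, and uses $\Ot(N)$ additional time.
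\end{lemma}

\begin{proof}
We try the guesses $s=1,\frac12,\frac14,\dots$ until one is accepted. For a guess $s$, let $\rho_0$ be the least power of two that is at least $16C/s^2$.

\paragraph{Step 1 (search).} Start with $X=\emptyset$ and with $\rho$ the least power of two that is at least $N$. While $\rho>\rho_0$, replace $X$ by the answer to \Local{} with radius $\rho$ and error $s\sqrt\rho/4$, and halve $\rho$. Finally, replace $X$ by the answer with radius $\rho_0$ and error $0$.

\paragraph{Step 2 (verification).} Check that another call with radius $\rho_0$ and error $0$ finds nothing heavier than $X$. Then do the following for each $\rho=\rho_0,2\rho_0,4\rho_0,\dots$ below $N$. Put $\lambda=s/\sqrt{2C\rho}$. Let $w^\lambda_p=w_p-\lambda$ for $p\in X$, and $w^\lambda_p=w_p+\lambda$ otherwise, so that
\[
w^\lambda(R)-w^\lambda(X)=w(R)-w(X)+\lambda\dist(X,R).
\]
Call \Local{} with weights $w^\lambda$, radius $2\rho$ and error $\lambda\rho/2$. Check that its answer $R$ satisfies $w^\lambda(R)-w^\lambda(X)\le\lambda\rho/2$. Accept $X$ if all checks pass.

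\medskip
An accepted range is optimal. The first check covers all ranges within distance $\rho_0$. If $\rho<\dist(X,R')\le2\rho$, the check for $\rho$ gives
\[
w(R')-w(X)+\lambda\rho<w^\lambda(R')-w^\lambda(X)\le\lambda\rho ,
\]
so $w(R')<w(X)$.

Now suppose that the instance is $s$-isolated for the current guess, and fix an optimal range $X^*$. The loop in Step~1 maintains $\dist(X,X^*)\le\rho$. Indeed, the new $X$ has weight at least $w(X^*)-s\sqrt\rho/4$, and $s\sqrt\rho\ge4$. Isolation then gives
\[
s\sqrt{\dist(X,X^*)}\le s\sqrt\rho/4+1\le s\sqrt\rho/2 .
\]
So the last call of Step~1 returns an optimal range $X$.

In Step~2 the answer $R$ lies at a distance $D\le2C\rho$ from $X$, and hence $\lambda D\le s\sqrt D$. By isolation, $w^\lambda(R)-w^\lambda(X)\le1\le\lambda\rho/2$. All checks pass.

Thus the algorithm stops, at the latest, at the first guess for which the instance is isolated. There are $O(\log N)$ guesses. Each makes $O(\log N)$ calls of precision $O(1/s)$.
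\end{proof}

\section{Algorithm for the \MaxRect{} problem}\label{sec:rect}

Theorems~\ref{thm:sample} and~\ref{thm:noise} follow by combining Lemmas~\ref{lem:models} and~\ref{lem:descent} with the next lemma.

\begin{lemma}\label{lem:rect}
For rectangles, \Local{} with $C=33$ can be solved without error by a randomized algorithm that takes time $\Ot(Nb^2)$ with probability at least $1-N^{-10}$.
\end{lemma}

We reduce to a problem on few marked points.

\begin{definition}[\Band{} problem]
We are given $n$ weighted \emph{marked} points, a closed horizontal band $B$ (possibly a line), an integer $k\ge1$, and $N'$ candidate $x$-coordinates. For each candidate $x_1$ we are given an interval of \emph{admissible} candidates $x_2\ge x_1$. Consider the rectangles $[x_1,x_2]\times[y_1,y_2]$ such that $(x_1,x_2)$ is admissible, $[y_1,y_2]$ contains the vertical extent of $B$, and fewer than $k$ marked points of the rectangle lie above $B$ and fewer than $k$ below $B$. Find one that maximizes the weight of its marked points.
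\end{definition}

\subsection{Solving \Band}

\begin{lemma}\label{lem:band}
\Band{} can be solved in time $\Ot(N'+nk)$.
\end{lemma}

\begin{proof}
Once $(x_1,x_2)$ is fixed, the upper and lower sides can be optimized separately. The best weight is the weight inside $B$, plus the best weight $f^+(x_1,x_2)$ above $B$, plus the best weight $f^-(x_1,x_2)$ below $B$. The first term is a difference of prefix sums. We describe $f^+$; the function $f^-$ is symmetric.

Sort the marked points above $B$ by height and by $x$-coordinate, breaking ties arbitrarily in both orders. Let $W(x_1,x_2)$ consist of the $k$ lowest of them in the slab $x_1\le x\le x_2$, or of all of them if there are fewer. This set determines $f^+$. We take the heaviest part of $W$ cut off by a horizontal line, and if $|W|=k$ the line must pass strictly below the last point of $W$. If $W$ is empty then $f^+=0$.

Only $O(nk)$ nonempty sets $W$ occur. Suppose that $|W|=k$ and that its last point is $p$. Among the points up to $p$ in the height order, $W$ is a block of $k$ consecutive points in the $x$-order, and it contains $p$. There are at most $k$ such blocks for each $p$. If $|W|<k$, then $W$ is a consecutive block among all points above $B$. In both cases, the pairs $(x_1,x_2)$ that yield $W$ are those whose slab contains the block but neither of its two neighbours. These pairs form a product of two intervals.

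We list the blocks by inserting the points in order of height into a search tree on $x$. Sliding or extending a block changes $O(1)$ of its points. We keep the current block in a balanced tree on its distinct heights, storing sums and maximum prefix sums. This gives all values of $f^+$ in time $\Ot(nk)$.

Therefore $f^++f^-$ is a sum of $O(nk)$ weighted indicator functions of rectangles in the $(x_1,x_2)$-plane. Sweep over $x_1$ with a segment tree on $x_2$ that supports range addition and range maximum. For each $x_1$, query its admissible interval. This finds the best pair, and a scan recovers $y_1$ and $y_2$.
\end{proof}

\subsection{Rounding the weights}

\begin{lemma}\label{lem:round}
There is $E=O(\log^4N)$ with the following property. Given weights $u_p\in[0,2]$ on $N$ points and $\gamma\ge2$, we can find a set $T_u$ of points such that
\[
\bigl|\gamma|T_u\cap R|-u(R)\bigr|\le\gamma E\qquad\text{for every rectangle }R .
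\]
The time is $\Ot(N)$ with probability at least $1-N^{-11}$.
\end{lemma}

\begin{proof}
Replace coordinates by ranks, breaking ties arbitrarily. Each point lies in $O(\log^2N)$ products of dyadic intervals, and each rectangle is a disjoint union of $O(\log^2N)$ such products. Apply Lemma~\ref{lem:als} to the incidence vectors of any subset of the points, scaled to norm at most $1$. We obtain signs whose sum is $O(\log^2N)$ in absolute value on every dyadic product, and hence $O(\log^4N)$ on every rectangle. The dyadic sums can be checked in time $\Ot(N)$, and we repeat in case of failure.

We now round bit by bit, as in~\cite{LSV86}. Truncate the numbers $u_p/\gamma\in[0,1]$ to $\lceil\log_2N\rceil$ binary places. This changes any sum by at most $1$. For $j$ from the last place to the first, compute signs for the points whose $j$th bit is $1$, and add $\pm2^{-j}$ accordingly. The numbers end in $\{0,1\}$. The errors form a geometric series with sum $O(\log^4N)$.
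\end{proof}

\subsection{\Local{} $\Rightarrow$ \Band}

\begin{proof}[Proof of Lemma~\ref{lem:rect}]
If $\Delta<8E$, mark all points with their true weights and put $k=4\rho+1$. Otherwise put $\gamma=\Delta/(4E)$ and apply Lemma~\ref{lem:round} to the positive part of $w$, the negative part of $w$, and the all-ones weights. Call the resulting sets $T_+$, $T_-$ and $T_1$, and mark their union. Give the marked points the weights $\gamma(\mathbf 1_{T_+}-\mathbf 1_{T_-})$, and put $k=\lfloor12\rho/\gamma+3E\rfloor+1$.

In the second case, a rectangle with $m$ points has between $m/\gamma-E$ and $3m/\gamma+3E$ marked points, and $\gamma E\le\rho/4$. So in both cases:
\begin{enumerate}
\item[(a)] the marked weight of any rectangle is within $\Delta/2$ of its true weight;
\item[(b)] a rectangle with at most $4\rho$ points has fewer than $k$ marked points;
\item[(c)] a rectangle with fewer than $k$ marked points has at most $13\rho$ points;
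\item[(d)] the number $n$ of marked points satisfies $nk=\Ot(N\rho/\max(\Delta,1)^2)=\Ot(Nb^2)$.
\end{enumerate}
By (a), it suffices to maximize the marked weight over a family that contains all ranges within distance $\rho$ of $X$ and none beyond distance $33\rho$. Below, $R'$ is a range with $\dist(X,R')\le\rho$. We represent a nonempty range by its bounding box, and the candidates are the $x$-coordinates of the input points.

\paragraph{Case $|X|>3\rho$.} Let $B$ extend from the $(\rho+1)$st lowest to the $(\rho+1)$st highest point of $X$. At most $\rho$ points of $X$ lie above $B$, at most $\rho$ lie below, and more than $\rho$ lie inside. Sort the input points in $B$ by $x$-coordinate. Those in $X$ form a block of this list. Call $(x_1,x_2)$ admissible if both ends of the block it defines are within $\rho$ positions of the corresponding ends for $X$.

The range $R'$ misses at most $\rho$ points of $X$. So its vertical extent contains that of $B$, and its block overlaps the block of $X$. The symmetric difference of two overlapping blocks is the sum of the displacements of their ends, so $R'$ is admissible. It has at most $2\rho$ points above $B$ and at most $2\rho$ below. By (b), it is feasible for \Band.

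Conversely, a feasible rectangle differs from $X$ in at most $2\rho$ points of $B$. Outside $B$ it has at most $26\rho$ points by (c), and $X$ has at most $2\rho$. Its distance from $X$ is at most $30\rho$. So one call to \Band{} suffices.

\paragraph{Case $|X|\le3\rho$.} Now $|R'|\le4\rho$. Let $B$ be the horizontal line through a point of median height. Call $(x_1,x_2)$ admissible if at most $4\rho$ points of $B$ lie in the slab. Solve \Band, choosing the horizontal sides at heights of input points. Recurse separately on the points strictly above $B$ and on those strictly below. Return the best rectangle found, or the empty range if that is better.

If $R'$ is nonempty, it is feasible at the first subproblem whose line meets it. Every feasible rectangle has at most $4\rho+26\rho$ points, so it lies within distance $33\rho$ of $X$. Each point takes part in $O(\log N)$ subproblems.

\medskip
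By Lemma~\ref{lem:band} and (d), the time in both cases is $\Ot(N+nk)=\Ot(Nb^2)$.
\end{proof}

\section{Algorithm for the \MaxHalf{} problem}\label{sec:half}

Theorem~\ref{thm:half} follows from Lemmas~\ref{lem:models} and~\ref{lem:descent} and the next lemma, applied with $\eps/2$. We take $M=N$ here, so that $L=\lceil\ln N\rceil$.

\begin{lemma}\label{lem:half}
Fix $d\ge2$ and $\eps>0$. For halfspaces in $\RR^d$ and a suitable constant $C$, \Local{} can be solved in time $O(N^{d/2+\eps}b^d)$ with negligible error probability.
\end{lemma}

The proof combines shallow cuttings with sampling at decreasing rates, in the spirit of~\cite{MP21}. Throughout, $r$ is a large constant depending on $d$ and $\eps$, and $C=r+1$.

\subsection{\Local{} $\Rightarrow$ a heaviest shallow point}

A closed halfspace can be enlarged slightly without gaining input points. Every range is therefore realized by an open set of halfspaces with no input point on the boundary, and we consider only such halfspaces.

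Write $X=\{p:\langle\theta_0,(p,1)\rangle>0\}$, and let $\hat p=(p,1)/\langle\theta_0,(p,1)\rangle$. The points $\hat p$ lie in a $d$-dimensional affine space. For the range $R$ defined by $\theta$, we have $p\in X\triangle R$ exactly when $\langle\theta,\hat p\rangle<0$. Negate the weights of the points of $X$. Then $w(R)-w(X)$ is the weight of a halfspace of the points $\hat p$, and $\dist(X,R)$ is the number of points in that halfspace. Every halfspace of the affine space arises in this way.

Treat upper and lower halfspaces separately, and dualize. We obtain $N$ weighted hyperplanes in $\RR^d$, and we consider points that lie on none of them. The \emph{level} of a point is the number of hyperplanes below it, and its \emph{value} is their total weight. We need a point of level at most $C\rho$ whose value is at least the best value at level at most $\rho$, minus $\Delta$.

\subsection{Covering the shallow points}

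We build a tree of simplices whose root is all of $\RR^d$. A node at depth $i$ is crossed by at most $m=N/r^i$ hyperplanes. It stores these, together with the number and weight of the hyperplanes entirely below it.

If $m/r\ge\rho$, apply the second part of Lemma~\ref{lem:cut} to the stored hyperplanes. This covers the points above at most $m/r$ of them by $O(r^{\lfloor d/2\rfloor})$ simplices, each crossed by at most $m/r$. Intersect these simplices with the node and triangulate, which increases their number by a factor depending only on $d$. Discard those with more than $\rho$ hyperplanes entirely below. The rest are the children.

The leaves cover all points of level at most $\rho$. Each leaf is crossed by at most $r\rho$ hyperplanes, so its points have level at most $C\rho$. For large $r$, the constant factors accumulated over the levels of the tree are at most $N^{\eps/3}$. There are thus $O(N^{\eps/3}(N/\rho)^{\lfloor d/2\rfloor})$ leaves. As $\lfloor d/2\rfloor\ge1$, the time to build the tree is $O(\rho)$ times this bound.

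\subsection{Estimating the values inside a leaf}

Let $\Delta'=\max(\Delta,1)$ and $m_j=r\rho/r^j$. We subdivide each leaf further, so that a simplex at depth $j$ below it is crossed by at most $m_j$ hyperplanes. We stop at the first depth with $m_j\le\Delta'/8$.

Draw nested random subsets $Q_0\supseteq Q_1\supseteq\cdots$ of the hyperplanes crossing the leaf. The set $Q_j$ contains each of them independently with probability
\[
\pi_j=\min(1,\ L^6m_j/\Delta'^2).
\]
Consider the sets of hyperplanes that cross one simplex and either cross a second simplex or lie below it. There are $N^{O(1)}$ such sets. If such a set $S$ has $|S|\le m_j$, estimate its size and weight by those of $S\cap Q_j$ divided by $\pi_j$. The estimates are exact if $\pi_j=1$. Otherwise, for $m_j>\Delta'/8$, Bernstein's inequality bounds both errors by
\begin{equation}\label{eq:err}
O\bigl(L\sqrt{m_j/\pi_j}+L^2/\pi_j\bigr)=O(\Delta'/L^2),
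\end{equation}
which is at most $m_j/(4r)$. This holds for all $S$ and $j$ simultaneously, except with negligible probability. In particular it applies to simplices chosen after seeing the samples.

A simplex at depth $j$ stores only the members of $Q_j$ that cross it. There are at most $2\pi_jm_j$ of these. Apply the first part of Lemma~\ref{lem:cut} to them with parameter $4r$, intersect with the simplex, and triangulate. This gives $O(r^d)$ children. Each is crossed by at most $\pi_jm_j/(2r)$ members of $Q_j$, and so by at most $m_j/r$ hyperplanes in all, by~\eqref{eq:err}. The list of a child is obtained by filtering the list of its parent.

Each simplex carries an estimate of the weight below it, which is exact at depth $0$. A child adds to its parent's estimate the estimated weight of the hyperplanes that cross the parent and lie below the child. Over $O(L)$ levels, the errors~\eqref{eq:err} add up to at most $\Delta'/4$. The hyperplanes crossing a final simplex have total absolute weight at most $\Delta'/4$. So its estimate is within $\Delta'/2$ of the value of each of its points.

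We return an interior point, on no hyperplane, of the final simplex with the largest estimate over all leaves. This loses at most $\Delta'$. If $\Delta<1$, then all rates used equal $1$ and no hyperplane crosses a final simplex, so the answer is exact.

The work at depth $j$ below one leaf is $O(N^{\eps/3}r^{dj}(1+L^6m_j^2/\Delta'^2))$. Since $d\ge2$ and $m_j=\Omega(\Delta')$, this is $\Ot(N^{\eps/3}(\rho/\Delta')^d)$. Drawing the samples costs $\Ot(\rho)$. The total time is
\[
\Ot\Bigl(N^{2\eps/3}(N/\rho)^{d/2}\bigl(\rho+(\rho/\Delta')^d\bigr)\Bigr)=O(N^{d/2+\eps}b^d),
\]
and we abort if this bound is exceeded. This proves Lemma~\ref{lem:half}.

\section{Hardness for random samples}\label{sec:hard}

In the plane our bounds are near-linear and hence essentially optimal. In higher dimensions, the exponent of Theorem~\ref{thm:half} is tied to the worst case by a standard sampling argument.

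\begin{theorem}
Fix $d\ge3$ and $\eps\in(0,1/2]$. Suppose that \MaxHalf{} in $\RR^d$ can be solved in time $O(N^{d/2-\eps})$, with probability $2/3$, on a sample from any distribution. Then it can be solved on any $m$ points with weights $\pm1$ in time $\Ot(m^{d-2\eps})$, with probability $3/5$.
\end{theorem}

\begin{proof}
Draw $N=\Theta(m^2\log m)$ of the $m$ labelled points, uniformly and with replacement, and let $\hat w(R)$ be the weight of a range $R$ in this sample. By Hoeffding's inequality and a union bound over the $m^{O(1)}$ ranges, with probability $0.99$ every range satisfies $|\hat w(R)/N-w(R)/m|<1/(2m)$. The weights $w(R)$ are integers, so a halfspace that is optimal for the sample is then optimal for the original instance.
\end{proof}

\end{document}
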